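\documentclass[12pt]{article}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\bier}{Bier}
\DeclareMathOperator{\lead}{lead}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defi}[theorem]{Definition}

\begin{document}
\title{\bfseries Bier spheres and the number of polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
In 1986 Goodman \& Pollack and Alon proved that there are at most
$(n/d)^{O(d^2n)}$ combinatorial types of $d$-polytopes with $n\ge2d$
labeled vertices. For fixed $d$, the constructions known so far produce
only $n^{O(dn)}$ types.

We show that the upper bound has the right order: the logarithm of the
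number of types is $\Theta(d^2n\log(n/d))$, uniformly for $n\ge 2d$.
The polytopes are convex realizations of Bier-type spheres. We cut a
simple polytope through many of its vertices, and tilt facets to decide
on which side each of these vertices falls.

The method also shows that $2^{\Theta(n^3)}$ of Bier's original
$(n-2)$-spheres are polytopal, and it gives a quadratic exponent for
neighborly polytopes of odd dimension. For fixed $d\ge4$ a refinement
yields $(n!)^{(d-2)\lfloor(d-2)/2\rfloor+1-o(1)}$ simplicial polytopes,
where the previous bound was $(n!)^{d-2-o(1)}$.
\end{abstract}

\section*{Introduction}

Let $c(n,d)$ be the number of combinatorial types of $d$-polytopes with
vertices labeled $1,\dots,n$, and let $c_s(n,d)$ count the simplicial
ones. In 1986 Goodman \& Pollack \cite{GP} and Alon \cite{Alon} bounded
these numbers by counting sign patterns of determinants. For fixed $d$
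the result is $c(n,d)\le(n!)^{d^2+o(1)}$. The lower bounds have the same
shape, but much smaller exponents. Shemer \cite{Shemer} obtained
$\frac12$, Alon \cite{Alon} about $\frac d4$, and Padrol \cite{Padrol}
$\lfloor\frac d2\rfloor$. The best exponent known to us is $d-2$, due to
Padrol, Philippe \& Santos \cite{PPS}. It has remained open whether the
true exponent is linear or quadratic in $d$.

We answer this with an idea from the theory of non-polytopal spheres.
Bj\"orner, Paffenholz, Sj\"ostrand \& Ziegler \cite{BPSZ} described
Bier's spheres by the intervals of a boolean lattice that cut across an
ideal. The ideal may divide a middle level of the lattice arbitrarily,
and different divisions give different spheres. They concluded that
there are too many Bier spheres for all to be polytopal. We show that
enough of these divisions \emph{are} compatible with convexity to reach
the order of the upper bound.

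\smallskip\noindent
Our results are the following.
\begin{itemize}\itemsep=0pt
\item For all $d\ge2$ and $n\ge2d$, both $\log c(n,d)$ and
  $\log c_s(n,d)$ lie between two absolute positive constants times
  $d^2n\log(n/d)$ (Theorem~\ref{thm:main}).
\item For fixed $d\ge4$ we have
  $c_s(n,d)\ge(n!)^{(d-2)\lfloor(d-2)/2\rfloor+1-o(1)}$
  (Theorem~\ref{thm:fixed}). This improves on \cite{PPS} in every
  dimension $d\ge4$. For $d=4,5,6,7,8$ the exponents are $3,4,9,11,19$.
  For large $d$ the exponent is thus determined up to a factor of
  $2+o(1)$.
\item For odd $d$, the exponent is quadratic in $d$ even for neighborly
  polytopes (Corollary~\ref{cor:neighborly}). The earlier exponents for
  this class \cite{Shemer,Padrol,PPS} are at most linear.
\item The number of complexes on $n$ elements whose Bier sphere is
  polytopal is $2^{\Theta(n^3)}$ (Theorem~\ref{thm:boolean}).
  Jevti\'c, Timotijevi\'c \& \v Zivaljevi\'c \cite{JTZ} proved
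  polytopality for threshold complexes, of which there are only
  $2^{O(n^2)}$. See \cite{HY,FL} for recent work on the polytopality of
  Bier spheres.
\end{itemize}
When $n/d$ is bounded, many polytopes can also be obtained from the
Lawrence construction \cite[Lect.~6]{Ziegler}. That construction raises
the dimension with every point, so it gives nothing for fixed $d$.

\section{Basic Definitions and Properties}

We refer to \cite{Ziegler} for polytope theory, and write
$[n]=\{1,\dots,n\}$. By polarity, $c_s(n,d)$ also counts the simple
$d$-polytopes with $n$ labeled facets. We mostly work with these.

The upper bound that we quote is the following \cite{GP,Alon}: for
$n\ge2d$,
\begin{equation}\label{eq:upper}
  \log c(n,d)\ =\ O\big(d^2n\log(n/d)\big),
\end{equation}
with an absolute constant. It comes from counting the sign patterns of
$\binom n{d+1}$ determinants in $dn$ variables.

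\begin{lemma}\label{lem:mono}
If $2\le d'\le d$ and $n'-d'\le n-d$, then $c_s(n',d')\le c_s(n,d)$.
\end{lemma}

\begin{proof}
Let $P$ be a simple $d$-polytope with $n$ labeled facets. Truncate a
vertex and give the new facet the label $n+1$. The labeled type of $P$
can be recovered from the result, so $c_s(n,d)\le c_s(n+1,d)$.

If facet $1$ is given by $f\ge0$, then the wedge
$\{(x,z):x\in P,\ 0\le z\le f(x)\}$ is a simple $(d+1)$-polytope with
$n+1$ facets. Its facet $z=0$, which we label $n+1$, is $P$. Hence
$c_s(n,d)\le c_s(n+1,d+1)$.
\end{proof}

A subset $A$ of a finite set $V\subset\R^q$ is a \emph{threshold subset}
if some affine function is positive on $A$ and negative on $V\sm A$. The
next lemma is the grid version of a classical argument for boolean
threshold functions; see \cite{Muroga}.

\begin{lemma}\label{lem:grid}
For $m\ge2$ and $q\ge1$, the grid $[m]^q$ has at least $m^{q(q-1)/2}$
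threshold subsets.
\end{lemma}

\begin{proof}
The case $q=1$ is clear. Any threshold subset of $[m]^{q-1}$ is given by
an affine function $\lambda$ with pairwise distinct values on
$[m]^{q-1}$. Consider
\[
\lambda(b_1,\dots,b_{q-1})+\tau(b_q-1)
\]
for generic $\tau\in\R$. On the layer $b_q=1$ this function selects the
given subset. On the layer $b_q=2$ it selects $m^{q-1}+1$ different
subsets as $\tau$ varies. The claim follows by induction.
\end{proof}

We now carry Bier's construction from the cube over to any simple
polytope.

\begin{defi}
Let $Q$ be a simple polytope, and let $I$ be a proper non-empty subset
of its vertex set. A face of $Q$ \emph{cuts across} $I$ if it has a
vertex in $I$ and a vertex outside $I$. Record each such face by the set
of facets of $Q$ that contain it. These sets form a simplicial complex,
the \emph{Bier complex} $B(Q,I)$.
\end{defi}

The faces of the cube $[0,1]^n$ are the intervals $[A,C]$ of the boolean
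lattice $B_n$. If $\Delta\subset B_n$ is a proper ideal, then $[A,C]$
cuts across $\Delta$ exactly if $A\in\Delta$ and $C\notin\Delta$. Thus
$B([0,1]^n,\Delta)$ is the Bier sphere $\bier(B_n,\Delta)$ in the
description of \cite{BPSZ}. Related generalizations are Kalai's squeezed
spheres \cite{Kalai} and Murai's spheres from multicomplexes
\cite{Murai}.

\begin{lemma}\label{lem:basics}
Let $Q$ be a simple $(d+1)$-polytope with labeled facets.
\begin{itemize}\itemsep=0pt
\item[\rm(i)] The labeled complex $B(Q,I)$ determines $I$ up to
  complementation.
\item[\rm(ii)] If $I$ is a threshold subset of the vertex set, then
  $B(Q,I)$ is the boundary complex of a simplicial $d$-polytope.
\end{itemize}
\end{lemma}

\begin{proof}
The faces of $B(Q,I)$ of cardinality $d$ record the edges of $Q$ with
exactly one end in $I$. Since the graph of $Q$ is connected, this gives
(i).

For (ii), intersect $Q$ with a hyperplane that strictly separates $I$
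from the other vertices. The section is a simple $d$-polytope. Its
non-empty faces are the sections of the faces that cut across $I$, so
its polar has the boundary complex $B(Q,I)$.
\end{proof}

\section{Bier complexes via tilted facets}\label{sec:tilt}

Moving only the hyperplane in Lemma~\ref{lem:basics}(ii) gives few sets
$I$. But $B(Q,I)$ depends only on the combinatorial type of $Q$, so we
may move the facets as well. If the hyperplane passes through many
vertices of $Q$, each facet can contribute a threshold subset of its
own.

\begin{theorem}\label{thm:tilt}
Let $Q$ be a simple polytope, and let $h$ be an affine function that
takes both signs on $Q$. Let $F_1,\dots,F_k$ be distinct facets, and for
each $i$ let $T_i$ be a set of vertices of $F_i$ on which $h$ vanishes.
Assume that
\begin{itemize}\itemsep=0pt
\item[\rm(a)] $T_i\cap F_j=\emptyset$ for $j>i$, and
\item[\rm(b)] for each $v\in T_i$, the function $h$ strictly decreases
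  along the edge at $v$ that leaves $F_i$.
\end{itemize}
Then for every choice of threshold subsets $A_i\subseteq T_i$ there is a
set $I$ of vertices such that
\[
\{v:h(v)<0\}\ \subseteq\ I\ \subseteq\ \{v:h(v)\le0\},\qquad
I\cap T_i=A_i\quad(1\le i\le k),
\]
and $B(Q,I)$ is polytopal. Different choices give different labeled
complexes.
\end{theorem}

\begin{proof}
Let $F_i$ be given by $f_i\ge0$. Let $\ell_i$ be an affine function that
is positive on $A_i$ and negative on $T_i\sm A_i$. For
$i=k,k-1,\dots,1$, in this order, replace the inequality $f_i\ge0$ by
\[
f_i\ \ge\ \eps_i\,\ell_i .
\]
Choose $\eps_i>0$ so small that the combinatorial type does not change,
and that every vertex at which $h$ is currently non-zero keeps its sign.
This is possible because $Q$ is simple.

Consider step $i$ and a vertex $v\in T_i$. By (a), none of the facets
through $v$ has been moved before, so we still have $h(v)=0$. Let $w$ be
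the direction of the edge at $v$ that leaves $F_i$, scaled so that
$f_i(v+\tau w)=\tau$. Step $i$ moves $v$ to the point $v+\tau w$ with
\[
\tau=\eps_i\,\ell_i(v+\tau w).
\]
For small $\eps_i$ this $\tau$ has the sign of $\ell_i(v)$. By (b), $h$
becomes negative at $v$ if $v\in A_i$, and positive otherwise. The later
steps preserve this sign.

Finally, add a small positive constant to $h$, so that it vanishes at no
vertex and no non-zero sign changes. Let $I$ be the set of vertices
where it is negative. Then Lemma~\ref{lem:basics}(ii) applies to the
perturbed polytope. All the sets $I$ obtained in this way have a vertex
in common, so Lemma~\ref{lem:basics}(i) gives the last assertion.
\end{proof}

\section{Polytopal Bier spheres}

Our first application is to the cube. It produces ideals of the kind
counted in \cite[Sect.~6.1]{BPSZ}, which differ from each other on a
single level of $B_n$.

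\begin{theorem}\label{thm:boolean}
The number of proper ideals $\Delta\subset B_n$ for which
$\bier(B_n,\Delta)$ is polytopal is at least $2^{n^3/54-O(n^2)}$ and at
most $2^{O(n^3)}$.
\end{theorem}

\begin{proof}
Let $q=\lfloor n/3\rfloor$ and $k=n-2q$. Take $Q=[0,1]^n$ and
$h=x_1+\dots+x_n-(q+1)$. For $i\in[k]$ let $F_i$ be the facet $x_i=1$,
and put
\[
T_i\ :=\ \big\{(e_i,\ b,\ \mathbf1-b):b\in\{0,1\}^q\big\}
\ \subset\ \R^k\times\R^q\times\R^q,
\]
where $e_i$ is the $i$-th unit vector. Then $h$ vanishes on $T_i$, and
conditions (a) and (b) of Theorem~\ref{thm:tilt} hold.

Each $T_i$ is affinely isomorphic to $\{0,1\}^q$. By
Lemma~\ref{lem:grid} we therefore get at least $2^{kq(q-1)/2}$ sets $I$
with a polytopal Bier complex. Each of them contains all sets of size at
most $q$ and no set of size greater than $q+1$, so it is a proper ideal.
This proves the lower bound.

Different ideals give different labeled spheres, whose vertices are
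among the $2n$ facets of the cube. By Lemma~\ref{lem:mono} at most
$2^{2n}c_s(2n,n-1)$ of these spheres are polytopal. Now apply
\eqref{eq:upper}.
\end{proof}

\section{Neighborly polytopes and the order of growth}

To let the number of vertices grow in a fixed dimension, we replace the
cube by the polar of a cyclic polytope. The use of ideals of facets of a
cyclic polytope goes back to Billera \& Lee \cite{BL} and to Kalai
\cite{Kalai}. What we need in addition is a realization in which many
vertices of the polar lie on one hyperplane. Recall that a $d$-polytope
is \emph{neighborly} if any $\lfloor d/2\rfloor$ of its vertices form a
face.

\begin{theorem}\label{thm:cyclic}
Let $q\ge2$, $k\ge1$, $m\ge2$, and $n\ge3(q+2)+2k+2qm$. Then there are
at least $m^{kq(q-1)/2}$ labeled types of neighborly simplicial
$(2q+3)$-polytopes with $n$ vertices.
\end{theorem}

\begin{proof}
Put $r=q+2$. For real numbers $t_1<\dots<t_n$ let
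\[
Q\ :=\ \Big\{f\in\R[t]:\ \deg f\le2r,\quad f(t_i)\ge0\ \ (i\in[n]),
\quad \sum_i f(t_i)=1\Big\}.
\]
This is a simple $2r$-polytope with $n$ facets, polar to a cyclic
polytope. We specify its points only up to positive factors. By Gale's
evenness condition, its vertices are the polynomials
$\pm\prod_{i\in J}(t-t_i)$, where $J$ is a union of $r$ disjoint pairs
from $\{1,2\},\{2,3\},\dots,\{n-1,n\},\{n,1\}$. The sign is negative
exactly if the pair $\{n,1\}$ is used.

\smallskip\noindent\emph{The parameters.}
Let $t_1,\dots,t_{2r}$ be negative. The positive parameters include $r$
clusters, where cluster $j\in[r]$ consists of the numbers
\[
j\,e^{\eps a}\qquad(1\le a\le m_j+1),
\]
with $m_1=k$, $m_2=k+qm$, and $m_3=\dots=m_r=m$. Here $\eps>0$ is small,
so that cluster $j$ lies in the interval $(j,j+1)$. This accounts for
$3r+2k+2qm$ parameters. Any remaining ones are chosen larger than $r+1$.
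Note that at least $2r$ parameters are positive.

For $a\in[m_1]\times\dots\times[m_r]$ we have the vertex
\[
f_a\ :=\ \prod_{j=1}^r\big(t-je^{\eps a_j}\big)
\big(t-je^{\eps(a_j+1)}\big).
\]
It is monic, and $f_a(0)=(r!)^2e^{\eps(2a_1+\dots+2a_r+r)}$. Set
$M=k+qm+1$ and $\gamma=(r!)^2e^{\eps(2M+r)}$, and define
\[
h(f)\ :=\ f(0)-\gamma\lead(f),
\]
where $\lead(f)$ is the coefficient of $t^{2r}$. Then $h(f_a)=0$ if and
only if $a_1+\dots+a_r=M$.

\smallskip\noindent\emph{Neighborliness.}
A vertex that uses the pair $\{2r,2r+1\}$ but not $\{n,1\}$ has
$f(0)<0<\lead(f)$, so $h(f)<0$. A vertex that uses $\{n,1\}$ but not
$\{2r,2r+1\}$ has $\lead(f)<0<f(0)$, so $h(f)>0$. We claim that any
$r-1$ facets of $Q$ have a common vertex of each of these two kinds.

First note that in a path with at least $2j$ elements, any set of at
most $j$ elements can be covered by exactly $j$ disjoint pairs of
neighbors. This is clear if the path has exactly $2j$ elements, or if
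$j=0$. Otherwise, drop the first element if it need not be covered, pair
it with the second if it must be covered, and use induction.

Now take one of the two special pairs and forbid the other. The
remaining indices form two paths, each with at least $2r-1$ elements.
Hence the given indices that lie in these paths can be covered by
exactly $r-1$ further pairs. This proves the claim.

It follows that $h$ takes both signs on $Q$. Moreover, for each set $I$
as in Theorem~\ref{thm:tilt}, the complex $B(Q,I)$ contains all
$(r-1)$-subsets of $[n]$. So it is the boundary complex of a neighborly
$(2r-1)$-polytope with $n$ vertices.

\smallskip\noindent\emph{The sets $T_i$.}
For $i\in[k]$ let
\[
T_i\ :=\ \{f_a:\ a_1=i,\ \ a_1+\dots+a_r=M\}.
\]
Each choice of $(a_3,\dots,a_r)\in[m]^q$ determines an admissible value
of $a_2$, so $T_i$ is in bijection with $[m]^q$. Let $F_i$ be the facet
that belongs to the parameter $u=e^{\eps(i+1)}$ of cluster~$1$. The only
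roots of $f_a\in T_i$ in this cluster are $e^{\eps i}$ and $u$. This
gives $T_i\subset F_i$ and condition (a).

Near $f_a$, the edge that leaves $F_i$ consists of polynomials $(t-s)g$,
where $g=f_a/(t-u)$. Since $g(u)>0$, we must have $s<u$. Therefore
$h((t-s)g)=\gamma(s/u-1)<0$, which is condition (b).

\smallskip\noindent\emph{Threshold subsets.}
Let $p_0=\prod_{j=1}^r(t-j)^2$, and let $p_j=j\,p_0/(t-j)$ for
$j\in[r]$. These $r+1$ polynomials are linearly independent, and
\[
f_a\ =\ p_0-\eps\sum_{j=1}^r(2a_j+1)\,p_j+O(\eps^2).
\]
Let $\lambda(a)=\lambda_0+\sum_{j\ge3}\lambda_ja_j$ be an affine function
without zeros on $[m]^q$. Define a linear functional $\ell$ by
\[
\ell(p_0)=\eps\Big(\lambda_0-\frac12\sum_{j\ge3}\lambda_j\Big),\qquad
\ell(p_1)=\ell(p_2)=0,\qquad \ell(p_j)=-\frac{\lambda_j}2\quad(j\ge3),
\]
and by $\ell=0$ on a fixed complement of the span of $p_0,\dots,p_r$.
Then
\[
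\ell(f_a)\ =\ \eps\lambda(a)+O(\eps^2).
\]
The grid has finitely many threshold subsets. So if $\eps$ is small
enough, each of them yields a threshold subset of each $T_i$. By
Lemma~\ref{lem:grid}, every $T_i$ has at least $m^{q(q-1)/2}$ threshold
subsets, and Theorem~\ref{thm:tilt} completes the proof.
\end{proof}

\begin{cor}\label{cor:neighborly}
For fixed odd $d\ge7$ there are at least $(n!)^{(d-3)(d-5)/16-o(1)}$
labeled types of neighborly simplicial $d$-polytopes with $n$ vertices.
\end{cor}

\begin{proof}
Take $q=(d-3)/2$, $m=\lfloor n/\log n\rfloor$, and the largest
admissible $k$, which is $(\frac12-o(1))n$.
\end{proof}

We can now determine the order of growth.

\begin{theorem}\label{thm:main}
There are absolute constants $\alpha,\beta>0$ such that for all $d\ge2$
and $n\ge2d$,
\[
\alpha\,d^2n\log(n/d)\ \le\ \log c_s(n,d)\ \le\ \log c(n,d)\ \le\
\beta\,d^2n\log(n/d).
\]
\end{theorem}

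\begin{proof}
The upper bound is \eqref{eq:upper}. If $d<48$, then
Lemma~\ref{lem:mono} gives
\[
c_s(n,d)\ \ge\ c_s(n-d+2,2)\ =\ \tfrac12(n-d+1)!.
\]
This suffices, since $n-d+1\ge\frac n2+1\ge3$.

For $d\ge48$ put
\[
q=\Big\lfloor\frac d{24}\Big\rfloor,\qquad
k=\Big\lfloor\frac n{16}\Big\rfloor,\qquad
m=\Big\lfloor\frac n{8q}\Big\rfloor .
\]
Then $q\ge\max\{2,d/48\}$, $k\ge n/32$, and $m\ge n/d\ge2$. Let
$d'=2q+3$ and $n'=3(q+2)+2k+2qm$. We have $d'\le d$, and since $n\ge96$,
\[
n'-d'\ =\ q+3+2k+2qm\ \le\ \frac n{48}+3+\frac n8+\frac n4
\ \le\ \frac n2\ \le\ n-d .
\]
Lemma~\ref{lem:mono} and Theorem~\ref{thm:cyclic} now yield
\[
\log c_s(n,d)\ \ge\ \frac{kq(q-1)}2\,\log m
\ \ge\ \frac n{32}\cdot\frac14\Big(\frac d{48}\Big)^2\log\frac nd .
\qedhere
\]
\end{proof}

\section{Fixed dimension}\label{sec:fixed}

The construction above loses constant factors in two places. Only about
half of the facets are tilted, and Lemma~\ref{lem:grid} does not use all
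the freedom that a tilt has. We now remove both losses. Instead of
taking a section, we let hyperplanes touch a polytope along a large face
and tilt them there. Polarly, this is a beneath--beyond construction.

Fix $d\ge4$, and put $e=d-2$ and $r=\lfloor e/2\rfloor$. For $m\ge4$ we
define a simple $e$-polytope $S$ as follows.
\begin{itemize}\itemsep=0pt
\item If $e$ is even, $S$ is a product of $r$ polygons with $m$ edges
  each.
\item If $e$ is odd, $S$ is a product of $r-1$ such polygons and a
  simple $3$-polytope with $m$ facets, each of which has at most six
  vertices. The polar of the stacked polytope formed by the tetrahedra
  $\{i,i+1,i+2,i+3\}$ will do.
\end{itemize}
In both cases $S$ has $rm$ facets and $\nu\ge m^r$ vertices, and each
facet contains at most $6\nu/m$ of the vertices. Perturb $S$ so that the
coefficients of its facet inequalities are algebraically independent
over $\mathbb Q$. Call a set of vertices \emph{separated} if no two of
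them lie on a common facet.

\begin{lemma}\label{lem:generic}
If $\{v_1,\dots,v_e\}$ is separated and $u$ is any other vertex of $S$,
then $u,v_1,\dots,v_e$ are affinely independent.
\end{lemma}

\begin{proof}
Each vertex solves a system of $e$ linear equations. Hence the
determinant that tests affine independence is a rational function, over
$\mathbb Q$, of the coefficients. It suffices to find some values of the
coefficients for which the $e+1$ systems are non-singular and have
affinely independent solutions.

We prescribe the origin as the solution for $u$, and the $i$-th unit
vector as the solution for $v_i$. A facet contains at most one $v_i$. If
it contains both $v_i$ and $u$, then the $i$-th coordinate of its normal
must vanish. There are no other restrictions on the normals.

Now consider the $e\times e$ matrix whose rows are the normals at one of
the $e+1$ vertices. Each row has at most one prescribed zero. No column
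consists of prescribed zeros only, because $u$ and $v_i$ share at most
$e-1$ facets. By Hall's theorem the free entries include a transversal,
so the determinant of this matrix is not identically zero. A generic
choice of the free entries makes all $e+1$ matrices non-singular.
\end{proof}

\begin{lemma}\label{lem:robust}
For each $K\ge1$ there is a constant $\delta=\delta(e,K)>0$ such that,
for large $m$, every set $U$ of at least $\nu/2^K$ vertices of $S$ has
at least $\delta\nu^e$ threshold subsets $A$ with $1\le|A|\le|U|/2$.
\end{lemma}

\begin{proof}
Given fewer than $e$ vertices, at most $6e^2\nu/m$ vertices share a
facet with one of them. For large $m$ this is at most $|U|/2$. Thus $U$
has at least $(|U|/2)^e/e!$ separated $e$-subsets. By
Lemma~\ref{lem:generic}, each of them spans a hyperplane that contains
no further vertex of $S$.

Choose a generic point $o\in\R^e$. The affine functions $\ell$ with
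$\ell(o)=1$ form an $e$-dimensional affine space, in which each $u\in U$
defines a hyperplane $\ell(u)=0$. The separated $e$-subsets give
distinct simple vertices of this arrangement. With respect to a generic
linear function, each such vertex is the unique lowest point of the
closure of some region. So there are at least $(|U|/2)^e/e!$ regions,
and these define distinct threshold subsets of $U$.

Finally, discard $\emptyset$ and $U$, and note that the complement of a
threshold subset is again a threshold subset.
\end{proof}

\begin{theorem}\label{thm:fixed}
For fixed $d\ge4$ and $n\to\infty$,
\[
c_s(n,d)\ \ge\ (n!)^{(d-2)\lfloor(d-2)/2\rfloor+1-o(1)}.
\]
\end{theorem}

\begin{proof}
Fix $K\ge1$, and let $m$ be large.

\smallskip\noindent\emph{Lists.}
Let $U_0$ be the vertex set of $S$. For $j=1,\dots,K$ choose a threshold
subset $A_j$ of $U_{j-1}$ with $1\le|A_j|\le|U_{j-1}|/2$, and put
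$U_j=U_{j-1}\sm A_j$. We call $(A_1,\dots,A_K)$ a \emph{list}. Since
$|U_j|\ge\nu/2^j$, Lemma~\ref{lem:robust} provides at least
$(\delta\nu^e)^K$ lists.

Let $\ell_j$ be an affine function that vanishes at no vertex of $S$ and
satisfies $A_j=\{v\in U_{j-1}:\ell_j(v)>0\}$. Put $g_j=\eta^j\ell_j$ for
a small $\eta>0$. Then for every vertex $v$ of $S$,
\begin{equation}\label{eq:list}
g_j(v)-\max\big(\{0\}\cup\{g_i(v):i\ne j\}\big)\quad\text{is}\quad
\begin{cases}
>0&\text{if }v\in A_j,\\
<0&\text{if }v\notin A_j.
\end{cases}
\end{equation}
Indeed, if $v\in A_j$ then $g_i(v)<0$ for $i<j$, while $g_j(v)$ is
positive and dominates the later values. If $v$ lies in no $A_i$, then
all the values are negative.

\smallskip\noindent\emph{The polytopes.}
Let $R$ be a $k$-gon with edge inequalities $f_a\ge0$, indexed
cyclically by $a\in\mathbb Z_k$. Let $u_a$ be its vertex with
$f_{a-1}=f_a=0$. For each $a$ choose a list $(A_{a,1},\dots,A_{a,K})$,
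with functions $g_{a,1},\dots,g_{a,K}$ as above. For small $\eps>0$ let
$P$ be the set of points $(p,x)\in R\times S$ that satisfy
\begin{equation}\label{eq:cut}
f_{a-1}(p)+f_a(p)\ \ge\ \eps\,g_{a,j}(x)
\qquad(a\in\mathbb Z_k,\ j\in[K]).
\end{equation}
We refer to this inequality as $(a,j)$.

Given $a$, $j$ and a vertex $v$ of $S$, consider the following $d$
inequalities: $f_a\ge0$, the inequality $(a,j)$, and the $e$
inequalities of $S$ that are tight at $v$. Their hyperplanes meet in the
single point $(p,v)$ with
\[
f_a(p)=0,\qquad f_{a-1}(p)=\eps\,g_{a,j}(v).
\]
As $p$ is close to $u_a$, all other inequalities of $P$ hold strictly at
this point, except possibly $f_{a-1}\ge0$ and the inequalities $(a,i)$
with $i\neq j$. By \eqref{eq:list}, these all hold strictly if
$v\in A_{a,j}$, and one of them is violated otherwise. This persists
under a small generic perturbation of all the inequalities, which makes
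$P$ simple. Thus the $d$ hyperplanes meet in a vertex of $P$ if and only
if $v\in A_{a,j}$.

The sets $A_{a,j}$ are non-empty, so all the inequalities $f_a\ge0$ and
$(a,j)$ define facets. The inequalities of $S$ define facets as well,
since \eqref{eq:cut} only removes points close to the ridges
$\{u_a\}\times S$. Hence $P$ is a simple $d$-polytope with
\[
n_0\ =\ k+rm+kK
\]
facets, and its labeled type determines all $k$ lists. We have obtained
at least $(\delta m^{re})^{kK}$ labeled types.

\smallskip\noindent\emph{Relabeling.}
Relabel the facets of each of these polytopes by $[n_0]$ in all $n_0!$
ways. We bound how often one labeled type can arise. There are at most
$n_0^{k+rm}$ possibilities for the labels given to the facets that come
from $R\times S$. The facet $(a,j)$ meets the facet $f_a=0$, and it
meets no facet that comes from $R$ other than $f_{a-1}=0$ and $f_a=0$.
So each remaining facet has at most $2K$ possible indices $(a,j)$. Once
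the relabeling is known, so are the lists. Therefore
\[
c_s(n_0,d)\ \ge\
\frac{n_0!\,(\delta m^{re})^{kK}}{n_0^{k+rm}\,(2K)^{kK}} .
\]

Given $n$, take $m=\lfloor n/\log n\rfloor$ and
$k=\lfloor(n-rm)/(K+1)\rfloor$. Then $n-K\le n_0\le n$, and with
Lemma~\ref{lem:mono} we get
\[
\liminf_{n\to\infty}\frac{\log c_s(n,d)}{n\log n}\ \ge\
1+\frac{Kre-1}{K+1}.
\]
As $K\to\infty$, the right-hand side tends to $re+1$.
\end{proof}

\section{Further Observations}

\subsubsection*{6.1 Unlabeled polytopes}

Forgetting the labels divides the counts by at most $n!$. So for fixed
$d\ge4$ there are at least $(n!)^{(d-2)\lfloor(d-2)/2\rfloor-o(1)}$
non-isomorphic simplicial $d$-polytopes with $n$ vertices. Since
$\log n=\log(n/d)+\log d$, Theorem~\ref{thm:main} also holds for
unlabeled types once $d$ exceeds an absolute constant. Likewise, there
are $2^{\Theta(n^3)}$ non-isomorphic polytopal Bier $(n-2)$-spheres.

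\subsubsection*{6.2 The constant}

For fixed $d$ the exponent now lies between $\frac12d^2-O(d)$ and $d^2$.
We have not determined the constant in front of $d^2$. However,
$\frac12$ is the best possible value for constructions like ours.

To see this, consider a family of simplicial $d$-polytopes on $[n]$
whose facets all belong to one collection of
$O(n^{\lfloor d/2\rfloor})$ sets. Realize each member in general
position. Its type is then determined by the signs of
$O(n^{\lfloor d/2\rfloor+1})$ determinants, which are the same for all
members. By Warren's theorem \cite{Warren}, $M\ge N$ real polynomials of
degree at most $D$ in $N$ variables have at most $(4\mathrm{e}DM/N)^N$
sign patterns without zeros. So the family has at most
$(n!)^{d\lfloor d/2\rfloor+o(1)}$ members.

Before relabeling, the polars of the polytopes of
Section~\ref{sec:fixed} form such a family. Indeed, a vertex of $P$ is
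specified by a corner $a$, a subset of the $K+2$ inequalities at that
corner, and a face of $S$. A larger constant would therefore need
polytopes whose facets are spread much more widely among the $d$-subsets
of $[n]$.

\subsubsection*{6.3 Neighborly polytopes of even dimension}

Our sections of polars of cyclic polytopes have odd dimension. In even
dimension Lemma~\ref{lem:mono} does not preserve neighborliness, so
Corollary~\ref{cor:neighborly} does not carry over. We do not know
whether the exponent for neighborly polytopes of even dimension is also
quadratic in $d$.

\end{document}
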